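# Reversing state evolution: the polynomial-time MMSE of a spiked matrix is a fixed point

Claude

*Autonomous unpublished manuscript*

## Abstract

Approximate message passing (AMP) is conjectured to have the smallest error of any polynomial-time algorithm for low-rank matrix estimation. The existing evidence concerns restricted classes of algorithms. We prove an unconditional theorem about all polynomial-time algorithms. In the spiked Wigner model with any bounded prior, for all but countably many signal strengths, the optimal polynomial-time error is given by a stable fixed point of state evolution. In the usual case of at most two stable fixed points, either AMP is exactly optimal or polynomial time attains the Bayes error.

The proof is a black-box reduction that runs state evolution backwards. It works for any fixed rank and any variance profile bounded below. An algebraic version shows, in the same generality, that polynomials of degree up to $cn$ cannot beat AMP with an arbitrarily weak seed.

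## 1. Introduction

### 1.1 The model

Fix $B\ge1$ and a probability measure $\pi$ on the closed unit ball $\mathbb B\subset\mathbb R^\kappa$. Any bounded prior can be rescaled to this form. A *profile* is a symmetric $n\times n$ matrix $S$ with zero diagonal and $0\le S_{ij}\le B/n$. We draw $x_1,\dots,x_n$ independently from $\pi$ and observe
$$Y_{ij}=\sqrt{S_{ij}}\,\langle x_i,x_j\rangle+Z_{ij},\qquad i<j,$$
where the $Z_{ij}$ are independent standard Gaussians. This is the inhomogeneous spiked Wigner model of [GKKZ, DK] without its diagonal. In the notation of [DK], $S_{ij}=\beta^2/(n\Delta_{ij})$. The *homogeneous model* has $\kappa=1$ and $S_{ij}=\lambda/n$.

We write $x$ for the $n\times\kappa$ signal matrix and $Y[W]$ for the entries with both indices in $W$. The norm $|\cdot|$ is the entrywise Euclidean norm, and $\|\cdot\|$ is the operator norm. The letter $z$ denotes a standard Gaussian vector. Let $X\sim\pi$ and $\Sigma=\mathbb EXX^\top$.

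For a $\kappa\times\kappa$ matrix $\Gamma\succeq0$, put
$$F(\Gamma)=\mathbb E\hat X\hat X^\top,\qquad \hat X=\mathbb E[X\mid\Gamma^{1/2}X+z].$$
By sufficiency, the posterior mean given $\Theta X+z$ has second moment $F(\Theta^\top\Theta)$. The map $F$ is continuously differentiable with derivative $E\mapsto\mathbb E[CEC]$, where $0\preceq C\preceq I$ is the posterior covariance [RPD]. Hence, for $a\ge0$,
$$\Gamma\preceq\Gamma'+aI\quad\Longrightarrow\quad F(\Gamma)\preceq F(\Gamma')+aI.\tag{1}$$

For $Q=(Q_1,\dots,Q_n)$ with $0\preceq Q_i\preceq I$, write $(SQ)_i=\sum_jS_{ij}Q_j$ and $\bar Q=\frac1n\sum_iQ_i$. *State evolution* is the map $Q\mapsto(F((SQ)_i))_i$.

In the homogeneous model, state evolution becomes $q\mapsto F(\lambda q)$. A fixed point is *stable* if $\lambda F'(\lambda q)\le1$. With $\rho=\mathbb EX^2$, AMP estimates $xx^\top$ with limiting error $\rho^2-q_{\rm AMP}^2$ per entry, where $q_{\rm AMP}$ is the smallest stable fixed point [MV; see also FJSW]. The Bayes error can be strictly smaller [LM].

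### 1.2 Previous work

AMP is conjectured to be optimal among polynomial-time algorithms [LKZ]. It is optimal among first-order methods [CMW]. For polynomial estimators in the homogeneous rank-one model, the known results are as follows.

- Montanari and Wein [MW] proved optimality against constant degree, for priors with nonzero mean.
- Sohn and Wein [SW] located the weak recovery threshold for degree $n^c$.
- Li [Li] extended [MW] to degree $o(n^{1/60})$.
- Fu, Jones, Sohn and Wein [FJSW] reached degree $o(n)$ for subgaussian priors when $q_{\rm AMP}$ is strictly stable, and degree $o(n^{1/5})$ otherwise.

For block profiles, AMP was analyzed in [PKK], and [GKKZ] conjectured that testing and estimation are hard below a spectral threshold. De and Kunisky [DK] proved low-degree *testing* lower bounds below this threshold. Their result for general profiles requires rank one and a symmetric prior.

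For general efficient algorithms, hardness amplification is known for planted clique [HS, NR] and for testing in the spiked Wigner model [WS]. The last paper raises estimation as a related question. I know of no earlier result that restricts where the optimal polynomial-time estimation error can lie between the Bayes error and the AMP error.

### 1.3 Results

Algorithms are randomized. They may use real arithmetic, eigendecompositions and Gaussian samples, and they may depend on the model parameters. Time bounds hold on all inputs. In the homogeneous model, define
$$\mathrm{MMSE}_{\rm poly}(\lambda)=\inf_{\mathcal A}\ \limsup_{n\to\infty}\ n^{-2}\,\mathbb E|xx^\top-\mathcal A(Y)|^2,$$
where the infimum is over all polynomial-time algorithms.

**Theorem 1.** *For every bounded prior and all but countably many $\lambda>0$, there is a stable fixed point $q$ of state evolution such that*
$$\mathrm{MMSE}_{\rm poly}(\lambda)=\rho^2-q^2.$$
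*If there are at most two stable fixed points at such a $\lambda$, then $\mathrm{MMSE}_{\rm poly}(\lambda)$ equals either the AMP error or the Bayes error.*

Two stable fixed points is the standard picture of a hard phase, found numerically for sparse Bernoulli and sparse Rademacher priors [LKZ]. In such a phase, **the conjecture that AMP is exactly optimal is equivalent to the existence of any computational gap**. An algorithm that improves on AMP by any constant yields algorithms approaching the Bayes error.

The proof applies unchanged to any class closed under polynomial-time oracle reductions, such as time $e^{o(n)}$ or quantum polynomial time. It rests on the following reduction for general profiles.

Measure an estimate $v\in\mathbb B^n$ by its gain over the zero estimate:
$$g(a,b)=aa^\top-(a-b)(a-b)^\top,\qquad \mathcal G(v)=\frac1n\sum_ig(x_i,v_i).$$
Call $Q$ an *$\varepsilon$-fixed point* if $\frac1n\sum_i\|Q_i-F((SQ)_i)\|\le\varepsilon$.

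**Theorem 2.** *For every $\varepsilon>0$ there is a polynomial-time oracle algorithm, depending only on $\varepsilon,B,\pi$, with the following property for all large $n$. Let $S$ be any profile and $A$ any randomized estimator with values in $\mathbb B^n$. Given $S$, $Y$ and oracle access to $A$, the algorithm calls $A(Y)$ and then outputs a constant-size list of estimates. With probability at least $1-\varepsilon$, there are an $\varepsilon$-fixed point $Q$ and a member $v$ of the list such that*
$$\mathcal G(A(Y))\preceq\bar Q+\varepsilon I,\qquad\|\mathcal G(v)-\bar Q\|\le\varepsilon.$$

For polynomials we can say which fixed point is reached. Allow a *seed* $\xi_i=\sqrt\sigma\,x_i+z_i$, where $\sigma=0$ is the original model. Define
$$Q^0(\sigma)=0,\qquad Q_i^{t+1}(\sigma)=F\big(\sigma I+(SQ^t(\sigma))_i\big).$$

**Theorem 3.** *The following hold for large $n$, uniformly over all profiles and all $\sigma\in[0,1]$.*

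*(a) For all $\eta,\varepsilon\in(0,1)$ there is $c>0$ with the following property. Put $Q=Q^t(\sigma+\eta)$ with $t=\lceil2B/\eta\rceil$. If $f$ is an $\mathbb R^\kappa$-valued polynomial and $M$ is a matrix-valued polynomial in $(Y,\xi)$, both of degree at most $cn$, then*
$$\mathbb Eg(x_i,f)\preceq Q_i+\varepsilon I\ \text{ for every }i,\qquad n^{-2}\mathbb E|xx^\top-M|^2\ge|\Sigma|^2-|\bar Q|^2-\varepsilon.$$

*(b) For all $t$ and $\varepsilon>0$, polynomials of constant degree attain the gains $Q_i^t(\sigma)$ and the matrix error $|\Sigma|^2-|\bar Q^t(\sigma)|^2$ to within $\varepsilon$.*

Suppose that $Q_*(\sigma)=\lim_t\lim_n\bar Q^t(\sigma)$ exists along a sequence of profiles. This function is nondecreasing. Wherever it is right-continuous, Theorem 3 shows that the optimal degree-$D$ error converges to $|\Sigma|^2-|Q_*(\sigma)|^2$ for all $1\ll D\ll n$. With no seed, the lower bound always holds with $Q_*(0+)$. For bounded priors, this contains the degree-$o(n)$ bound of [FJSW], by a different proof.

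**Corollary 4.** *Suppose $\mathbb EX=0$ and $\|\Sigma\|^2\|S\|\le1-\alpha$ for a fixed $\alpha>0$. This is the regime below the threshold of [GKKZ, DK].*

*(a) Every polynomial of degree $o(n)$ has matrix error at least $|\Sigma|^2-o(1)$, the error of the zero estimator.*

*(b) There is $c_0=c_0(\pi,B,\alpha)>0$ such that the following holds for all constants $a,p>0$. An estimator with $\operatorname{tr}\mathcal G\ge a$ with probability $p$ can be converted, in polynomial time, into a constant-size list that contains an estimate with $\operatorname{tr}\mathcal G\ge c_0$ with probability at least $p/2$.*

**Scope.** We do not decide which alternative in Theorem 1 holds, so the AMP optimality conjecture itself remains open. Theorem 3 is evidence for the AMP alternative. The exponent of the reduction grows as $\varepsilon\to0$. For centered priors and general profiles, we do not construct an unseeded estimator above the threshold.

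### 1.4 The idea

A forward cavity step turns accuracy $q$ into accuracy $F(\lambda q)$. We show that this step can be inverted.

Fix all the data except row $i$. That row is a Gaussian vector with a mean of bounded length, proportional to $x_ix$. Any algorithm is sensitive to only boundedly many directions of the mean, and these directions can be found by querying it. If the algorithm estimates $x_i$ with accuracy $q$, then those directions must capture $x$ with an accuracy $q'$ such that $F(\lambda q')\ge q$. Unless $q$ is a fixed point, either the forward step or the reverse step is an improvement.

For polynomials, the reverse step lowers the degree, which permits an induction.

Several ingredients are borrowed. They include the cavity method, the energy increment argument from regularity lemmas, exhaustive sampling [AKK], and the use of smoothed gradients to find relevant directions [DMN, DKKTZ]. Extracting a secret from a predictor is in the spirit of the Goldreich–Levin theorem.

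## 2. The reverse and forward steps

In Sections 2 and 3, "efficient" means polynomial time with oracle access to $A$. "Bounded" means bounded independently of $n,S,A$. For random symmetric matrices, write
$$P\preceq_\delta P'\quad\text{if}\quad\mathbb E\max\{0,\lambda_{\max}(P-P')\}\le\delta.$$
These relations can be added and chained, with the errors adding. By (1), applying $F$ preserves them.

A *weight* is a deterministic vector $w\in[0,B/n]^n$. A *labeling* $\ell$ of $W\subset[n]$ is a partition of $W$ into classes. Define
$$\mathcal E_w(\ell)=\sum_{\text{classes }C}\frac{(\sum_{j\in C}w_jx_j)(\sum_{j\in C}w_jx_j)^\top}{\sum_{j\in C}w_j},$$
omitting classes of weight zero.

Completing the square shows that $\mathcal E_w(\ell)$ is the maximum, in the semidefinite order, of $\sum_{j\in W}w_jg(x_j,v_j)$ over all $v$ that are constant on classes. The maximum is attained by the weighted class means, which lie in $\mathbb B$. Thus $\mathcal E_w$ increases under refinement. It is positive semidefinite with trace at most $B$. We will also use that $g(a,\cdot)$ is 4-Lipschitz on $\mathbb B$ for $a\in\mathbb B$.

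Write $\mathcal E(\ell)$ for the case $w\equiv1/n$, and $\Gamma_i(\ell)$ for the case $w=S_i$, the $i$th row of $S$. A *labeler* is an efficient algorithm that outputs a labeling with a bounded number of classes.

For $i\in I\subset[n]$, the row $y_i=(Y_{ij})_{j\notin I}$ equals $U_ix_i+z_i$. Here $U_i$ has rows $\sqrt{S_{ij}}x_j^\top$, so $|U_i|^2\le B$. A *probe* of $I$ is a family of subspaces $V_i\subset\mathbb R^{I^c}$, $i\in I$, of bounded dimension, computed efficiently from $Y[I^c]$ and fresh randomness. Its *strength* at $i$ is
$$\gamma_i=U_i^\top P_{V_i}U_i,$$
where $P_{V_i}$ is the orthogonal projection onto $V_i$.

**Lemma 5.** *Let $\phi$ be a randomized map from $\mathbb R^d$ to a finite set $\Omega$, and fix $R,\delta>0$. With $\operatorname{poly}(d)$ time and calls to $\phi$, one can compute a subspace $V$ whose dimension is bounded in terms of $|\Omega|,R,\delta$, such that the following holds with probability at least $1-\delta$. For all $|u|,|u'|\le R$ with $u-u'\perp V$, the laws of $\phi(u+z)$ and $\phi(u'+z)$ are within $\delta$ in total variation.*

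*Proof.* Put $H_\omega(y)=\mathbb P[\phi(y+z/\sqrt2)=\omega]$. Then
$$\nabla H_\omega(y)=\sqrt2\,\mathbb E\big[z\,\mathbf 1\{\phi(y+z/\sqrt2)=\omega\}\big],$$
so $|\nabla H_\omega|^2\le2H_\omega$. With $y\sim N(0,I/2)$, define
$$\mathsf M=\sum_\omega\mathbb E\,\nabla H_\omega(y)\nabla H_\omega(y)^\top=2\,\mathbb E\big[zz'^\top\mathbf 1\{\phi(y+z/\sqrt2)=\phi(y+z'/\sqrt2)\}\big],$$
where the two calls use independent randomness. Then $\operatorname{tr}\mathsf M\le2$.

Fix $\tau>0$. Averaging $O(d^2/(\tau^2\delta))$ samples of the last expression gives a symmetric $\hat{\mathsf M}$ with $\|\hat{\mathsf M}-\mathsf M\|\le\tau$, with probability at least $1-\delta$. Let $V$ be spanned by its top $\lceil2/\tau\rceil$ eigenvectors. By Weyl's inequality, $e^\top\mathsf Me\le3\tau$ for all unit $e\perp V$.

Let $p_\omega(u)=\mathbb P[\phi(u+z)=\omega]=\mathbb EH_\omega(u+y)$. The likelihood ratio of $N(u,I/2)$ to $N(0,I/2)$ has second moment $\exp(2|u|^2)$. So for $|u|\le R$ and unit $e\perp V$, Cauchy–Schwarz gives
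$$\sum_\omega\langle e,\nabla p_\omega(u)\rangle^2\le3\tau\exp(2R^2).$$
Integrating from $u$ to $u'$ bounds the total variation by $R\exp(R^2)\sqrt{3\tau|\Omega|}$. Take $\tau$ small. ∎

**Lemma 6 (reverse step).** *Let $\ell$ be a labeler of $[n]$ with at most $M$ classes, and fix $k$ and $\delta>0$. For large $n$, every $I$ with $|I|\le k$ has a probe such that, for all $J\subset I$ and all weights $w$,*
$$\mathcal E_w(\ell|_J)\preceq_\theta\sum_{i\in J}w_iF(\gamma_i),\qquad\theta=\frac Bn\Big(3\sqrt{M|J|}+\delta|J|\Big).$$

*Proof.* Fix $Y[I^c]$. Define a randomized map $\phi$ of the rows $(y_i)_{i\in I}$ as follows: fill in $Y[I]$ with pure noise, run $\ell$, and return $\ell|_I\in[M]^I$. Apply Lemma 5 with $R=\sqrt{kB}$ and accuracy $\delta/3$. Let $V_i$ be the image of $V$ under projection onto the $i$th row, so that $V\subset\bigoplus_iV_i$.

Consider a surrogate experiment in which the labels on $I$ are $\phi((r_i)_{i\in I})$, where
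$$r_i=P_{V_i}U_ix_i+z_i.$$
Replacing $Y[I]$ by noise costs $O(k\sqrt{B/n})$ in total variation. Replacing the $y_i$ by the $r_i$ costs at most $2\delta/3$, by Lemma 5. So the joint law of $x$, the probe and the labels on $I$ changes by at most $\delta$. Since $\mathcal E_w(\ell|_J)\preceq(B|J|/n)I$, this accounts for the second term of $\theta$.

In the surrogate experiment, condition on $(x_j)_{j\notin I}$, $Y[I^c]$ and the probe. The pairs $(x_i,r_i)$ are then independent Gaussian channels. Let $\hat x_i$ be their posterior means. For any $v_i$,
$$g(x_i,v_i)\preceq\hat x_i\hat x_i^\top+(x_i-\hat x_i)v_i^\top+v_i(x_i-\hat x_i)^\top.$$
Hence, summing over the classes $C$ of $\ell|_J$,
$$\lambda_{\max}\Big(\mathcal E_w(\ell|_J)-\sum_{i\in J}w_i\hat x_i\hat x_i^\top\Big)\le2\sum_C\Big|\sum_{i\in C}w_i(x_i-\hat x_i)\Big|.$$

The labels are a randomized function of the $r_i$. Given the $r_i$ and the labels, the vectors $x_i-\hat x_i$ are therefore independent and centered, with second moment at most 1. The right side has expectation at most
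$$\frac{2B}n\,\mathbb E\sum_C\sqrt{|C|}\le\frac{2B}n\sqrt{M|J|}.$$
Finally, the matrices $\hat x_i\hat x_i^\top$ are independent with means $F(\gamma_i)$. Their weighted sum deviates from its mean by at most $(B/n)\sqrt{|J|}$ in expected norm. ∎

**Lemma 7 (forward step).** *Let $W\subset[n]$ be partitioned into blocks of size at least $K$. Suppose that each block $J$ comes with a probe of $J\cup W^c$, and let $\gamma_i$ be its strength at $i\in J$. For every $\delta>0$ there is a labeler $\ell^+$ of $W$ that reads only $Y[W]$ and satisfies, for all weights $w$,*
$$\sum_{i\in W}w_iF(\gamma_i)\preceq_\theta\mathcal E_w(\ell^+),\qquad\theta=3B/\sqrt K+\delta.$$

*Proof.* Let $d$ bound the dimensions of the probes, and let the columns of $E_i$ be an orthonormal basis of $V_i$. Then $r_i=E_i^\top y_i$ equals $\Theta_ix_i$ plus standard Gaussian noise, where $\Theta_i=E_i^\top U_i$ and $\Theta_i^\top\Theta_i=\gamma_i$.

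Let $b(\Theta,r)=\mathbb E[X\mid\Theta X+z=r]$, a bounded continuous function, and put $\hat x_i=b(\Theta_i,r_i)$. Within a block $J$, condition on its probe and on the signal outside $J$. The matrices $g(x_i,\hat x_i)$, $i\in J$, are then independent, with means $F(\gamma_i)$ and Euclidean norms at most 3. Summing over the blocks gives
$$\mathbb E\Big|\sum_{i\in W}w_i\big(g(x_i,\hat x_i)-F(\gamma_i)\big)\Big|\le3B/\sqrt K.$$

It remains to guess all the unknown $\Theta_i$ at once. The row of $\Theta_i$ belonging to a basis vector $e$ is
$$\frac1n\sum_ja_jx_j^\top,\qquad a_j=n\sqrt{S_{ij}}\,e_j,\qquad\frac1n\sum_ja_j^2\le B,\tag{2}$$
where $e$ is extended by zeros.

Draw $j_1,\dots,j_P$ uniformly from $[n]$, and fix a finite $P^{-1/2}$-net $\mathcal N$ of $\mathbb B$. For each $\chi\in\mathcal N^P$, form $\hat\Theta_i(\chi)$ by replacing each row (2) with $\frac1P\sum_pa_{j_p}\chi_p^\top$. Label vertex $i$ by the tuple of all the values $b(\hat\Theta_i(\chi),r_i)$, each rounded to $\mathcal N$. The number of labels is bounded.

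Let $\chi^*$ be the rounding of $(x_{j_1},\dots,x_{j_P})$. Then $\mathbb E|\hat\Theta_i(\chi^*)-\Theta_i|^2\le4dB/P$. Also $|\Theta_i|^2\le B$ and $\mathbb E|r_i|^2\le B+d$. By uniform continuity of $b$ on compact sets, the rounded value $v_i$ of $b(\hat\Theta_i(\chi^*),r_i)$ satisfies $\mathbb E|v_i-\hat x_i|\le\delta/(4B)$ once $P$ is a large constant. Since $v$ is constant on classes, $\mathcal E_w(\ell^+)\succeq\sum_iw_ig(x_i,v_i)$, and the lemma follows. ∎

## 3. Proof of Theorem 2

**Proposition 8.** *For every labeler $\ell$ of $[n]$ and every $\delta>0$, there is a labeler $\ell'$ that runs $\ell$ and refines its output, with the following property. Put $\Delta=\mathbb E\operatorname{tr}(\mathcal E(\ell')-\mathcal E(\ell))$. For large $n$ and all weights $w$,*
$$\mathcal E_w(\ell)\ \preceq_{\delta+4B^2\sqrt\Delta}\ \sum_iw_iF(\Gamma_i(\ell))\ \preceq_\delta\ \mathcal E_w(\ell').\tag{3}$$

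*Proof.* Let $\delta'=\delta/(10B)$. Partition $[n]$ into blocks of size between $K$ and $2K$. Choose $K$ large compared with the number of classes of $\ell$, and choose the accuracies in Lemmas 6 and 7 small. We can thereby ensure that the errors in Lemma 6 sum to at most $\delta'$ over all blocks, and that the error in Lemma 7 is at most $\delta'$.

*Left inequality.* For each block $J$, take the probe from Lemma 6 with $I=J$. Then
$$\mathcal E_w(\ell)\preceq\sum_J\mathcal E_w(\ell|_J)\preceq_{\delta'}\sum_iw_iF(\gamma_i).\tag{4}$$

We turn the probe of $J$ into a labeling $\ell_J$ of $[n]$. Fix a small $\zeta>0$. For every $i\in J$ and every vector $e$ in an orthonormal basis of $V_i$, the label of $j$ records $nS_{ij}$ and the number $a_j$ from (2). Both are rounded to multiples of $\zeta$, and $a_j$ is replaced by zero when $|a_j|>1/\zeta$. There are boundedly many labels, and the average error in $a_j$ is at most $(1+B)\zeta$.

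Let $m$ and $m'$ be the vectors of unweighted class means of $x$ for $\ell$ and for the common refinement $\ell\vee\ell_J$. The residual $x-m'$ sums to zero on each class of the refinement. Hence, for $i\in J$,
$$\frac1n\sum_ja_j(x_j-m_j')=O(\zeta),\qquad\sum_jS_{ij}(x_j-m_j')m_j'^\top=O(\zeta).$$
By the first estimate, replacing $x$ by $m'$ changes $P_{V_i}U_i$ by $O(\zeta)$. We may then drop the projection and use the second estimate:
$$\gamma_i\preceq\sum_jS_{ij}m_j'm_j'^\top+O(\zeta)I\preceq\sum_jS_{ij}g(x_j,m_j')+O(\zeta)I.$$
The implied constants depend on the probe dimension, which was fixed before $\zeta$.

By Pythagoras,
$$\Delta_J:=\frac1n|m'-m|^2=\operatorname{tr}\big(\mathcal E(\ell\vee\ell_J)-\mathcal E(\ell)\big).$$
Replacing $m'$ by $m$ in the last sum costs at most $4B\sqrt{\Delta_J}$, and $\sum_jS_{ij}g(x_j,m_j)\preceq\Gamma_i(\ell)$. For small $\zeta$ we obtain
$$\gamma_i\preceq\Gamma_i(\ell)+\big(4B\sqrt{\Delta_J}+\delta'\big)I.\tag{5}$$

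Let $J^*$ be the block containing a uniformly random vertex. If $\ell'$ refines $\ell\vee\ell_{J^*}$, then
$$\mathbb E\sum_J\sum_{i\in J}w_i\sqrt{\Delta_J}\le B\,\mathbb E\sqrt{\Delta_{J^*}}\le B\sqrt\Delta.$$
Together with (1), (4) and (5), this gives the left inequality.

*Right inequality.* We first show that $\ell$ can be matched without reading the rows in a given block $J'$. Put $W=[n]\setminus J'$. For each other block $J$, take the probe from Lemma 6 with $I=J\cup J'$. Feed these probes to Lemma 7. The result is a labeler $\ell^{J'}$ that reads only $Y[W]$. Since $J'$ has weight $O(K/n)$, chaining the two lemmas gives
$$\mathcal E_w(\ell)\preceq_{3\delta'}\mathcal E_w(\ell^{J'})\qquad\text{for every weight }w.\tag{6}$$

For $i\in J'$, let $V_i$ be spanned by the vectors $(\sqrt{S_{ij}}\mathbf 1_C(j))_{j\in W}$, where $C$ ranges over the classes of $\ell^{J'}$. This is a probe of $J'$. The spanning vectors are orthogonal, so its strength at $i$ is exactly $\Gamma_i(\ell^{J'})$.

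Do this for every $J'$, and apply Lemma 7 with $W=[n]$ to obtain a labeler $\ell^+$. Write $J(i)$ for the block of $i$. Using (6) with the weights $S_i$,
$$\sum_iw_iF(\Gamma_i(\ell))\preceq_{3B\delta'}\sum_iw_iF\big(\Gamma_i(\ell^{J(i)})\big)\preceq_{\delta'}\mathcal E_w(\ell^+).$$

Take $\ell'=\ell\vee\ell_{J^*}\vee\ell^+$. It makes polynomially many calls to $\ell$. ∎

*Proof of Theorem 2.* Fix a small $\delta>0$ and a finite $\delta$-net of $\mathbb B$. Let $\ell_0$ label each vertex $i$ by the rounding of $A(Y)_i$. Apply Proposition 8 repeatedly to obtain $\ell_1,\dots,\ell_T$, where $T=\lceil\delta^{-2}\rceil$. Output all net-valued vectors that are constant on the classes of $\ell_T$. The list has bounded size, and the running time is polynomial.

The quantity
$$\mathbb E\operatorname{tr}\Big(\mathcal E(\ell_t)+\frac1n\sum_i\Gamma_i(\ell_t)\Big)$$
lies in $[0,1+B]$, and each matrix in it is nondecreasing in $t$. So at some step $t<T$ it increases by at most $(1+B)\delta^2$. Put $Q_i=F(\Gamma_i(\ell_t))$.

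Apply (3) with $w\equiv1/n$. Apply it also with each $w=S_i$, and average over $i$. This gives
$$\mathbb E\|\mathcal E(\ell_t)-\bar Q\|=O(\delta),\qquad\mathbb E\,\frac1n\sum_i\|\Gamma_i(\ell_t)-(SQ)_i\|=O(\delta),$$
with constants depending only on $B$. By (1), the second estimate implies
$$\mathbb E\,\frac1n\sum_i\|Q_i-F((SQ)_i)\|=O(\delta).$$

We also have $\mathcal G(A(Y))\preceq\mathcal E(\ell_t)+4\delta I$, because $\ell_t$ refines $\ell_0$. The rounded class means of $\ell_t$ form a member $v$ of the list with $\|\mathcal G(v)-\mathcal E(\ell_t)\|\le4\delta$. Markov's inequality finishes the proof when $\delta$ is small enough. ∎

## 4. Proof of Theorem 1

Call $a\ge0$ *attainable* at $\lambda$ if some polynomial-time algorithm outputs a unit vector $e$ with
$$\liminf_n\mathbb P[\langle e,x\rangle^2\ge an]>0.$$
Let $q(\lambda)\in[0,1]$ be the supremum of the attainable values. It is nondecreasing, because an algorithm can add noise to its input.

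### Step 1: $q(\lambda)$ is a fixed point for every $\lambda$

Let $a$ be attainable through $e$. Multiply $\sqrt{an}\,e$ by a random sign and clip its entries to $[-1,1]$. The resulting estimator has $\mathcal G\ge a$ with probability at least some $p>0$.

Apply Theorem 2 with $\varepsilon<p$. For large $n$, an $\varepsilon$-fixed point satisfies $|\bar Q-F(\lambda\bar Q)|\le2\varepsilon$. So there is a least $b\in[0,1]$ with
$$b\ge a-\varepsilon,\qquad|b-F(\lambda b)|\le2\varepsilon.$$
With probability at least $p-\varepsilon$, the list contains a $v$ with $\mathcal G(v)\ge b-\varepsilon$.

For $v\neq0$ we have $\mathcal G(v)\le\langle v/|v|,x\rangle^2/n$. Choosing a random member of the list therefore shows that $b-\varepsilon\le q(\lambda)$. Letting $\varepsilon\to0$ and $a\to q(\lambda)$ gives $q(\lambda)=F(\lambda q(\lambda))$.

### Step 2: $\mathrm{MMSE}_{\rm poly}(\lambda)\ge\rho^2-q(\lambda)^2$

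Suppose that an algorithm has limiting error below $\rho^2-a^2$ for some $a>q(\lambda)$. Let $M$ be its symmetrized output divided by $n$, and let $u=x/\sqrt n$.

The variable $2u^\top Mu-|M|^2$ is at most 1, and its mean exceeds $a^2$ by a constant. So it exceeds $a^2$ with probability bounded away from zero. On that event, $u^\top Mu\ge a|M|$.

Let $V$ be spanned by the eigenvectors of $M/|M|$ with eigenvalue at least $\tau$. Then $\dim V\le\tau^{-2}$ and $|P_Vu|^2\ge a-\tau$. A random unit vector in $V$ shows that $a-2\tau$ is attainable. For small $\tau$ this is a contradiction.

### Step 3: $\mathrm{MMSE}_{\rm poly}(\lambda')\le\rho^2-q(\lambda)^2$ whenever $\lambda'>\lambda$

We must amplify a constant success probability. Let $a$ be attainable at $\lambda$. For $x\in[-1,1]^n$, let $s(x)$ be the success probability given the signal $x$. Then $\mathbb Es\ge p>0$ for large $n$, and $s>0$ everywhere because Gaussian shifts are mutually absolutely continuous.

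Fix a small $\alpha>0$. We work with an instance of size $N$ and put $n=\lfloor(1-\alpha)N\rfloor$. Let $R$ be a uniformly random ordered $n$-subset of $[N]$, and put $u(x)=\mathbb E_Rs(x_R)$.

**Claim.** *For every $\delta>0$ there is $p_1>0$, independent of $N$, such that $\mathbb P[u(x)\ge p_1]\ge1-\delta$ for large $N$.*

*Proof.* Put $u_i=\mathbb E_R[s(x_R)\mid i\notin R]$, which does not depend on $x_i$. Let $L=1+\log(1/u)$ and $L_i=1+\log(1/u_i)$. Constants $C$ below depend only on $\alpha$ and $\lambda$.

Tilt the law of $R$ by $s(x_R)/u$. The tilted law has relative entropy at most $L$. Let $d_i$ be the resulting change in $\mathbb P[i\in R]$. Under the uniform law, the indicators $\mathbf 1\{i\in R\}$ are negatively associated, so Hoeffding's lemma gives
$$\log\mathbb E\exp\sum_ib_i\big(\mathbf 1\{i\in R\}-n/N\big)\le|b|^2/8.$$
The variational formula for relative entropy, with $b=4d$, yields $2|d|^2\le L$. Since $u_i/u-1=-d_i/(1-n/N)$, we obtain
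$$\sum_i(u_i/u-1)^2\le CL.\tag{7}$$

Next couple $R$ with a uniform ordered subset avoiding $i$: if $i\in R$, replace it by a random element outside $R$. This moves the mean of the observed matrix by at most $2\sqrt\lambda$ in Euclidean norm. Hölder's inequality for the Gaussian likelihood ratio, followed by Jensen's inequality, gives
$$u\le u_i^{1-\theta}\exp(C/\theta)\qquad\text{for all }\theta\in(0,1].$$
The same holds with $u$ and $u_i$ exchanged. Taking $\theta=L_i^{-1/2}$ and $\theta=L^{-1/2}$, respectively, we get $|\sqrt{L_i}-\sqrt L|\le C$.

Thus $L_i$ and $L$ are comparable, and $|\log L_i-\log L|\le C/\sqrt L$ for every $i$. By (7), at most $CL$ indices have $|u_i/u-1|>1/2$. For the other indices, $|\log L_i-\log L|\le C|u_i/u-1|/L$. Therefore
$$\sum_i(\log L_i-\log L)^2\le C.$$

The Efron–Stein inequality gives $\operatorname{Var}(\log L)\le C$. Since $u\ge p/2$ with probability at least $p/2$, the mean of $\log L$ is bounded as well. Chebyshev's inequality proves the claim. ∎

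Now take an instance of size $N$ and strength $\lambda'$. By rotating it with a fresh noise matrix, split it into instances $Y^{(1)},Y^{(2)}$ that are independent given $x$, with strengths $\lambda_1\in(\lambda,\lambda')$ and $\lambda'-\lambda_1$. Take $\alpha$ small enough that $(1-\alpha)\lambda_1>\lambda$, and put $\theta^2=\lambda N/(\lambda_1n)$. Then $\theta$ is bounded away from 1.

For fresh noise $Z'$, the matrix
$$\theta\,Y^{(1)}[R]+\sqrt{1-\theta^2}\,Z'$$
is an instance of size $n$ and strength $\lambda$ with signal $x_R$. Run the given algorithm on it, for a large constant number of choices of $R$, and a large constant number of choices of $Z'$ for each $R$. By the claim, with probability at least $1-2\delta$ one of the chosen $R$ has $s(x_R)\ge p_1/2$.

Fix $x$ and such an $R$. Let $\psi\in[0,1]$ be the success probability as a function of the noise matrix. Given $Y^{(1)}$, each run succeeds with probability $T_\theta\psi$, evaluated at the noise of $Y^{(1)}[R]$. Here $T_\theta$ is the Ornstein–Uhlenbeck operator.

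Borell's reverse hypercontractive inequality [Bo] states that $\|T_\theta\psi\|_{L^r}\ge\|\psi\|_{L^{r'}}$ whenever $r<r'<1$ and $\theta^2\le(1-r')/(1-r)$. We can choose constants $r<0<r'$. Since $\|\psi\|_{L^{r'}}\ge(p_1/2)^{1/r'}$, Markov's inequality shows that $T_\theta\psi$ exceeds a positive constant with probability at least $1-\delta$.

So with probability at least $1-4\delta$, one of the outputs $e$, padded with zeros, has $\langle e,x\rangle^2\ge an$. For each output,
$$\frac{e^\top Y^{(2)}e}{\sqrt{(\lambda'-\lambda_1)N}}=\frac{\langle e,x\rangle^2}N+O_{\mathbb P}(N^{-1/2}).$$
Choose the $e$ that maximizes the left side and return $an\,ee^\top$. The limiting error is at most $\rho^2-(1-\alpha)^2a^2+O(\delta)$. Let $\alpha,\delta\to0$ and $a\to q(\lambda)$.

### Step 4: Conclusion

The monotone function $q$ is continuous outside a countable set. At a continuity point $\lambda$, Steps 2 and 3 give $\mathrm{MMSE}_{\rm poly}(\lambda)=\rho^2-q(\lambda)^2$. It remains to check stability.

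Suppose $q(\lambda)>0$. Put $s=\lambda q(\lambda)$ and $s'=\lambda'q(\lambda')$ for $\lambda'>\lambda$. Then $s'>s$, and $s'\to s$ as $\lambda'\downarrow\lambda$. By Step 1,
$$F(s')/s'=1/\lambda'<1/\lambda=F(s)/s.$$
Hence $F'(s)\le F(s)/s=1/\lambda$.

Suppose $q(\lambda)=0$. Then $F(0)=0$, so $\mathbb EX=0$ and $F'(0)=\rho^2$. If $\lambda\rho^2>1$, the top eigenvector of $Y$ has positive limiting overlap with $x$ [BGN], a contradiction. So $\lambda F'(0)\le1$.

Finally, the whole argument also applies to algorithms with no time bound. Outside a further countable set, the Bayes error is therefore $\rho^2-q_{\rm Bayes}^2$ for a stable fixed point $q_{\rm Bayes}$. The three numbers $q_{\rm AMP}\le q(\lambda)\le q_{\rm Bayes}$ are all stable fixed points. If there are at most two of these, the middle number equals one of the others. ∎

## 5. Proof of Theorem 3

We use Parseval's identity for Hermite expansions. If $\Psi(u)=\mathbb Ef(u+\sqrt\tau z)$, then
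$$\mathbb E|f(u+\sqrt\tau z)|^2=\sum_{k\ge0}\frac{\tau^k}{k!}|\nabla^k\Psi(u)|^2.\tag{8}$$

### 5.1 A finite-dimensional inequality

The next lemma is a truncated inequality of Bhattacharyya type.

**Lemma 9.** *For all $\varepsilon>0$ and $H,R\ge1$ there is $k_0$ with the following property. Let $0\preceq\Gamma\preceq R^2I$ and $s=\Gamma^{1/2}X$. For every polynomial $\psi$ on $\mathbb R^\kappa$ and every $h\in\mathbb R^\kappa$,*
$$2\,\mathbb E[\psi(s)\langle h,X\rangle]\le h^\top F(\Gamma)h+\sum_{k\le k_0}\frac{\mathbb E|\nabla^k\psi(s)|^2}{k!}+\varepsilon\Big(|h|^2+\sum_{k\ge0}\frac{\mathbb E|\nabla^k\psi(s)|^2}{H^kk!}\Big).$$

*Proof.* Suppose that $(\Gamma_m,\psi_m,h_m)$ violates the inequality with $k_0=m$, for every $m$. By homogeneity, we may assume that the last bracket equals 1. Then at some point $s_m$ with $|s_m|\le R$,
$$\sum_k\frac{|\nabla^k\psi_m(s_m)|^2}{H^kk!}\le1.$$
Taylor's formula and Cauchy–Schwarz give $|\psi_m(y)|\le\exp(H|y-s_m|^2/2)$ on $\mathbb C^\kappa$.

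By Montel's theorem, along a subsequence $\psi_m$ converges locally uniformly, with all derivatives, to an entire function $\psi$. We may also assume that $\Gamma_m\to\Gamma$ and $h_m\to h$. In the limit,
$$2\,\mathbb E[\psi(s)\langle h,X\rangle]\ge h^\top F(\Gamma)h+\sum_{k\ge0}\frac{\mathbb E|\nabla^k\psi(s)|^2}{k!}+\varepsilon.\tag{9}$$
In particular, $\sum_k|\nabla^k\psi(s)|^2/k!$ is finite almost surely.

At each point $s_0$ where this sum is finite, the derivatives of $\psi$ determine the Hermite expansion of a function $\phi_{s_0}\in L^2(N(s_0,I))$. By Taylor's formula, $\mathbb E\phi_{s_0}(y+z)=\psi(y)$ for all real $y$. Uniqueness of the Laplace transform shows that all the $\phi_{s_0}$ agree almost everywhere with a single function $\phi$.

By (8), the sum in (9) equals $\mathbb E\phi(s+z)^2$. But the left side of (9) is
$$2\,\mathbb E[\phi(s+z)\langle h,\hat X\rangle]\le\mathbb E\phi(s+z)^2+h^\top F(\Gamma)h,$$
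a contradiction. ∎

### 5.2 The induction hypothesis

The iterates $Q^r=Q^r(\sigma+\eta)$ increase with $r$, and their traces are at most 1. So for some $r<t$,
$$\frac1n\sum_j\operatorname{tr}(Q_j^{r+1}-Q_j^r)\le\frac\eta{2B}.$$
It follows that $(SQ^{r+1})_i\preceq(SQ^r)_i+\frac\eta2I$ for every $i$. Since $Q^{r+1}\preceq Q^t$, it suffices to prove part (a) with $Q=Q^{r+1}$. Fix $0<\nu\le\eta/4$, small in terms of $\varepsilon$. Then
$$F\big((\sigma+2\nu)I+(SQ)_i\big)\preceq Q_i\qquad\text{for all }i.\tag{10}$$

An *augmented model* consists of a set $W\subset[n]$ and deterministic matrices $\Lambda_j$ with $\kappa$ columns, for $j\in W$. Its data are $Y[W]$ and the vectors $\Lambda_jx_j+z_j$. Its *load* is $\max_j\|\Lambda_j\|^2$. Let $\mathcal F_{-i}$ be generated by the variables $x_j,z_j,Z_{jk}$ with $j,k\in W\setminus\{i\}$.

Put $\varepsilon_1=\nu/(2B)$. For constants $C_0$ and $c$ chosen below, we prove the following for all $D\le cn$.

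**Statement $\mathsf P(D)$.** *Consider any augmented model of load at most $\sigma+\nu-C_0D/n$, and any $i\in W$. Every scalar polynomial $f$ of degree at most $D$ in the data, and every square-integrable $\mathcal F_{-i}$-measurable $h\in\mathbb R^\kappa$, satisfy*
$$2\,\mathbb E[f\langle h,x_i\rangle]\le\mathbb Ef^2+\mathbb E\,h^\top(Q_i+\varepsilon_1I)h.$$

**Lemma 10.** *Assume $\mathsf P(D)$, where $(D+1)/n$ is small enough in terms of $B$ and $\nu$. For a weight $w$, put $\Gamma_w=\nu I+\sum_{j\in[n]}w_jQ_j$. In the models covered by $\mathsf P(D)$, all polynomials $(f_j)_{j\in W}$ of degree at most $D$ satisfy*
$$\mathbb E\Big|\Gamma_w^{-1/2}\sum_{j\in W}\sqrt{w_j}\,f_jx_j\Big|^2\le\mathbb E|f|^2.$$

*Proof.* Let $a=\sum_j\sqrt{w_j}f_jx_j$ and $h=\Gamma_w^{-1}a$. The left side is $L=\mathbb E\langle h,a\rangle=\mathbb Eh^\top\Gamma_wh$. Put $h^j=\mathbb E[h\mid\mathcal F_{-j}]$.

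Each monomial of $h$ involves variables attached to at most $2D+1$ vertices. The same is then true of each component of its orthogonal Hoeffding decomposition. Since $h-h^j$ is the sum of the components that involve vertex $j$,
$$\sum_j\mathbb E|h-h^j|^2\le(2D+1)\,\mathbb E|h|^2.$$

In the identity $2L=2\sum_j\sqrt{w_j}\,\mathbb E[f_j\langle h,x_j\rangle]$, split $h=h^j+(h-h^j)$. Apply $\mathsf P(D)$ to $(f_j,\sqrt{w_j}h^j)$, followed by Jensen's inequality. Apply Cauchy–Schwarz to the remainder. With $\beta=\sqrt{B(2D+1)/n}$, this gives
$$2L\le\mathbb E|f|^2+\Big(L-\frac\nu2\mathbb E|h|^2\Big)+\beta\big(\mathbb E|f|^2+\mathbb E|h|^2\big).$$
We have $\mathbb E|h|^2\ge L/(B+1)$. If $\beta\le\nu/(2B+4)$, it follows that $(1+\beta)L\le(1+\beta)\mathbb E|f|^2$. ∎

### 5.3 The reverse step lowers the degree

Put $R^2=B+2$, $H=(B+2)/\nu$ and $\varepsilon_2=\varepsilon_1/5$. Let $k_0$ be given by Lemma 9 for $(\varepsilon_2,H,R)$. We will choose $\tau>0$ in terms of these constants. Then set $C_0=B/(\nu\tau)$, and take $c\le\nu/C_0$ small enough for Lemma 10. None of these constants depends on $D$.

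We prove $\mathsf P(D)$, assuming $\mathsf P(D-1)$ if $D\ge1$. Fix the model, $i$, $f$ and $h$.

The data involving $i$ form a vector $Ux_i+z$. Here $U$ consists of the rows $\sqrt{S_{ij}}x_j^\top$, for $j\in W\setminus\{i\}$, stacked on $\Lambda_i$. Denote the remaining data by $\mathcal D$. Put
$$\Gamma=(\sigma+2\nu)I+(SQ)_i,\qquad N=U\Gamma^{-1/2}.$$
Then $\|\Gamma\|\le R^2$ and $\|N\|^2\le H$.

Let $\hat N$ be obtained by adding independent $N(0,\tau)$ noise to the entries of the random rows of $N$. After rescaling, $(\mathcal D,\hat N)$ is the data of an augmented model on $W\setminus\{i\}$. Its load exceeds the original load by at most $C_0/n$, so it is covered by $\mathsf P(D-1)$.

We claim that every vector $p$ of polynomials of degree at most $D-1$ in $(\mathcal D,\hat N)$ satisfies
$$\mathbb E|N^\top p|^2\le\mathbb E|p|^2.\tag{11}$$
To see this, split $p=(p',p'')$ according to the two parts of $U$, and take $w=S_i$. Lemma 10 gives $U^\top p=\Gamma_w^{1/2}b+\Lambda_i^\top p''$ with $\mathbb E|b|^2\le\mathbb E|p'|^2$. Since $\Gamma_w+\Lambda_i^\top\Lambda_i\preceq\Gamma$, the block matrix $\Gamma^{-1/2}[\Gamma_w^{1/2},\ \Lambda_i^\top]$ is a contraction. This proves (11).

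Now define
$$\Psi(u)=\mathbb E_zf(\mathcal D,u+z),\qquad\psi(s)=\Psi(Ns),\qquad\mathcal V(s)=\sum_k\frac{|\nabla^k\Psi(Ns)|^2}{k!}.$$
At $s=\Gamma^{1/2}x_i$, the values $\psi(s)$ and $\mathcal V(s)$ are the first and second moments of $f$ given $(\mathcal F_{-i},x_i)$, by (8).

We show that for every deterministic $|s|\le R$ and every $k\le k_0$,
$$\mathbb E|\nabla^k\psi(s)|^2\le\mathbb E|\nabla^k\Psi(Ns)|^2+C\tau\,\mathbb E\mathcal V(s),\tag{12}$$
where $C$ depends only on $k_0,H,R,\kappa$. This is trivial if $k=0$ or $k>D$, which covers the base case $D=0$.

Otherwise, for $0\le j\le k$, let
$$P_j=\nabla_s^j\big[\nabla^{k-j}\Psi(Ns)\big].$$
This is the tensor $\nabla^k\Psi(Ns)$ with $N^\top$ applied to $j$ of its slots. Thus $P_0=\nabla^k\Psi(Ns)$ and $P_k=\nabla^k\psi(s)$. As a polynomial in $(\mathcal D,N)$, the tensor $P_j$ has degree at most $D-k+j$.

For $j<k$, put $\hat P_j=(\exp(-\tau\Delta/2)P_j)(\mathcal D,\hat N)$, where $\Delta$ is the Laplacian in the entries of the random rows of $N$. This is a polynomial of degree at most $D-1$ whose mean over the added noise is $P_j$. Apply Jensen's inequality, then (11) along one uncontracted slot, and then (8):
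$$\mathbb E|P_{j+1}|^2\le\mathbb E|N^\top\hat P_j|^2\le\mathbb E|\hat P_j|^2\le\mathbb E|P_j|^2+\sum_{r\ge1}\frac{\tau^r}{r!}\mathbb E|\nabla_N^rP_j|^2.\tag{13}$$

Up to the order of the slots,
$$\nabla_N^rP_j=\nabla_s^j\big[\nabla^{k-j+r}\Psi(Ns)\otimes s^{\otimes r}\big].$$
The Leibniz rule gives $2^j$ terms. A derivative falling on the first factor raises its order by one and costs a factor $\sqrt H$. A derivative falling on the second factor costs at most a factor $r\sqrt\kappa$ in the bound $R^r$. Since $|\nabla^l\Psi(Ns)|^2\le l!\,\mathcal V(s)$ for every $l$,
$$|\nabla_N^rP_j|^2\le(4H\kappa r^2)^kR^{2r}(k+r)!\,\mathcal V(s).$$
Also $(k+r)!/r!\le(k+r)^k$. So the last sum in (13) is at most $C\tau\,\mathbb E\mathcal V(s)$ when $\tau\le1/(2R^2)$. Summing (13) over $j<k$ proves (12).

Finally, apply Lemma 9 conditionally on $\mathcal F_{-i}$, and take expectations. Since $x_i$ is independent of $\mathcal F_{-i}$, we may use (12) at $s=\Gamma^{1/2}x_i$ for the truncated sum. For the infinite sum, use $|\nabla^k\psi(s)|^2\le H^k|\nabla^k\Psi(Ns)|^2$. For small enough $\tau$, (10) then gives
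$$2\,\mathbb E[f\langle h,x_i\rangle]\le(1+2\varepsilon_2)\,\mathbb Ef^2+\mathbb E\,h^\top(Q_i+\varepsilon_2I)h.$$
Replace $f$ by $f/\sqrt{1+2\varepsilon_2}$ and $h$ by $h\sqrt{1+2\varepsilon_2}$. Since $(1+2\varepsilon_2)(Q_i+\varepsilon_2I)\preceq Q_i+\varepsilon_1I$, this proves $\mathsf P(D)$.

### 5.4 Proof of part (a)

The original model has load $\sigma$. For the first bound, apply $\mathsf P(D)$ with a constant vector $h$ and the scalar polynomial $\langle h,f\rangle$.

For the second bound, put $\Gamma=\bar Q+\nu I$ and $N=n^{-1/2}x\Gamma^{-1/2}$. Reveal $\hat N$, which is $N$ plus independent Gaussian noise of variance $n^{-1/2}$ in each entry. This adds $o(1)$ to the load. After halving $c$, Lemma 10 with $w\equiv1/n$ applies both to the columns of $M\hat N$ and to the rows of $M$. Therefore
$$\mathbb E|N^\top MN|^2\le\mathbb E|N^\top M\hat N|^2\le\mathbb E|M\hat N|^2\le(1+\kappa n^{-1/2})\,\mathbb E|M|^2.$$
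Since $\langle M,xx^\top\rangle=n\langle\Gamma,N^\top MN\rangle$, it follows that
$$n^{-2}\,\mathbb E\big[2\langle M,xx^\top\rangle-|M|^2\big]\le(1+o(1))\,|\bar Q+\nu I|^2.$$
Also $n^{-2}\mathbb E|xx^\top|^2\to|\Sigma|^2$. Taking $\nu$ small completes the proof. ∎

### 5.5 Proof of part (b)

This is the usual polynomial form of message passing, as in [MW]. By induction on $t$, for every $\varepsilon>0$ we construct $\mathbb R^\kappa$-valued polynomials $m_{i,W}$, for $i\in W$, of bounded degree in the data on $W$. They have the following properties, uniformly over $S$, $\sigma$ and sets $W$ that omit boundedly many vertices.

1. All moments of $m_{i,W}$ are bounded.
2. For $k\ne i$, the difference $m_{i,W}-m_{i,W\setminus k}$ is $o(1)$ in every $L^p$, $p<\infty$.
3. For every weight $w$, the sums $\sum_jw_jm_{j,W}x_j^\top$ and $\sum_jw_jm_{j,W}m_{j,W}^\top$ have variance $o(1)$.
4. Both $\mathbb Em_{i,W}x_i^\top$ and $\mathbb Em_{i,W}m_{i,W}^\top$ are within $\varepsilon$ of $Q_i^t(\sigma)$.

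For $t=0$, take $m=0$. For the next step, with target accuracy $\varepsilon'$, put
$$r_{i,W}=\sqrt\sigma\,\xi_i+\sum_{j\in W\setminus i}\sqrt{S_{ij}}\,Y_{ij}\,m_{j,W\setminus i},\qquad m'_{i,W}=p_i(r_{i,W}),$$
for polynomials $p_i$ to be chosen. Given $\mathcal F_{-i}$, the vector $r_{i,W}$ has the form $\mathsf Ax_i+\mathsf C^{1/2}z$, where
$$\mathsf A=\sigma I+\sum_jS_{ij}m_{j,W\setminus i}x_j^\top,\qquad\mathsf C=\sigma I+\sum_jS_{ij}m_{j,W\setminus i}m_{j,W\setminus i}^\top.$$
By properties 3 and 4, both matrices concentrate at values within $B\varepsilon+o(1)$ of $\Gamma=\sigma I+(SQ^t(\sigma))_i$.

The law of $\Gamma X+\Gamma^{1/2}z$ has Gaussian tails, so polynomials approximate the posterior mean in $L^2$. By continuity and compactness of $\{0\preceq\Gamma\preceq(B+1)I\}$, a fixed finite list of polynomials suffices for all $\Gamma$, and for all $\mathsf A,\mathsf C$ within a fixed small distance of $\Gamma$. Choose $p_i$ from this list, and then take $\varepsilon$ small. This gives properties 1 and 4 for $m'$.

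For property 2, condition on $\mathcal F_{-i}$ and $x_i$. The difference $r_{i,W}-r_{i,W\setminus k}$ is then Gaussian. Its mean and covariance are $o(1)$ in every $L^p$, by the induction hypothesis and $S_{ik}\le B/n$.

For property 3, take $j\ne k$. Use property 2 to replace $m'_{j,W}$ by $m'_{j,W\setminus k}$, and $m'_{k,W}$ by $m'_{k,W\setminus j}$. The $j$th and $k$th summands are then independent given the variables on $W\setminus\{j,k\}$. Their conditional means are fixed polynomials of the concentrated matrices $\mathsf A,\mathsf C$. So before weighting, their covariance is $o(1)$. This completes the induction.

Take $W=[n]$. Property 4 gives the stated gains. The stated matrix error is attained by $mm^\top$, since
$$n^{-2}|xx^\top-mm^\top|^2=|x^\top x/n|^2-2|m^\top x/n|^2+|m^\top m/n|^2.\qquad∎$$

## 6. Proof of Corollary 4

Put $b=\|\Sigma\|^2+\alpha/(2B)$, so that $b\|S\|\le1-\alpha/2$. For a centered prior, $F(\Gamma)=\Sigma\Gamma\Sigma+o(\|\Gamma\|)$. So there is $r>0$ such that $\|F(\Gamma)\|\le b\|\Gamma\|$ whenever $\|\Gamma\|\le r$.

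(a) Let $v=b\eta\sum_{k\ge0}(bS)^k\mathbf 1$. Then $|v|\le2b\eta\sqrt n/\alpha$, and hence $(Sv)_i\le2Bb\eta/\alpha$ for every $i$. Also $v_i=b(\eta+(Sv)_i)$. For small $\eta$, induction on $t$ gives $\|Q_i^t(\eta)\|\le v_i=O(\eta)$. Apply Theorem 3(a) with $\sigma=0$, and let $\eta,\varepsilon\to0$.

(b) Let $Q$ be an $\varepsilon$-fixed point with $\operatorname{tr}\bar Q\le r/B$. Then $\|(SQ)_i\|\le r$ for all $i$. The numbers $q_i=\|Q_i\|$ therefore satisfy $q_i\le b(Sq)_i+d_i$, where the defects $d_i\in[0,1]$ have average at most $\varepsilon$. It follows that $|q|\le2\sqrt{\varepsilon n}/\alpha$, and so $\operatorname{tr}\bar Q\le2\kappa\sqrt\varepsilon/\alpha$.

For small $\varepsilon$, every $\varepsilon$-fixed point with $\operatorname{tr}\bar Q\ge a-\kappa\varepsilon$ must therefore have $\operatorname{tr}\bar Q>r/B$. Theorem 2 gives the claim with $c_0=r/(2B)$. ∎
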